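\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\rad}{\mathrm{rad}}

\title{Rational points on smooth complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study smooth complete intersections of dimension at least three over number fields. Assuming the $abc$ inequality for number fields of bounded degree, we show that they can violate the Hasse principle and that the existence of rational points on them is undecidable. The earlier constructions of such counterexamples assume Lang's conjectures for higher dimensional varieties.

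In the first part we bound the conductor and the discriminant of a root of a polynomial which takes many power values. This estimate is unconditional.

In the second part we construct counterexamples to the Hasse principle over any number field. For threefolds over $\QQ$ it suffices to know $abc$ with some exponent for fields of degree at most three. The exponent $1+\epsilon$ gives an explicit family in $\PP^7$.

In the last part we embed an arbitrary projective variety into a smooth complete intersection with exactly the same rational points.
\end{abstract}

\section{Introduction}

A smooth complete intersection of dimension at least three is geometrically simply connected and has no nonconstant Brauer classes. It is an old problem whether such a variety over a number field can violate the Hasse principle; see \cite{sw,po1}. In this paper we reduce that problem, and the corresponding decision problem, to the $abc$ inequality in bounded degree. \emph{All the results on rational points stated below are conditional on a form of this inequality.} We discuss its status in \S\ref{sec:hyp}.

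\subsection{The Hasse principle}

We begin with a concrete Diophantine problem.

\subsubsection{A system of diagonal equations}

Let $m$ be a prime and let $u$ be a prime with $u\equiv1$ modulo $(16m^{10})!$. Put $x_i=z_i^m$ for $0\le i\le 6$ and $x_7=uz_7^m$, and consider
\begin{equation}\label{eq:system}
x_i-4x_{i+1}+6x_{i+2}-4x_{i+3}+x_{i+4}=0,\qquad i=0,1,2,3.
\end{equation}
These equations define a smooth threefold in $\PP^7_\QQ$.

\medskip\noindent\textbf{Corollary.}
\emph{Assume $(abc)_3$. If $m$ is sufficiently large, then for every $u$ as above the system \eqref{eq:system} has a nonzero solution over $\RR$ and over every $\QQ_p$, but none over $\QQ$.}

\subsubsection{The $abc$ inequality in bounded degree}\label{sec:hyp}

Let $h$ be the absolute logarithmic Weil height. For a number field $L$ of discriminant $D_L$ and $x\in L\setminus\{0,1\}$ put
\[
d_L=\frac{\log|D_L|}{[L:\QQ]},\qquad \rad_L(x)=\frac1{[L:\QQ]}\sum_w\log N_w.
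\]
Here $w$ runs over the finite places of $L$ at which $x$ or $1-x$ is not a unit, and $N_w$ is the norm of $w$. The following is the $abc$ conjecture in Vojta's form \cite{vo1}.

\medskip\noindent\textbf{Hypothesis $(abc)_d$.}
\emph{For every $\kappa>1$ there is $c$ such that all number fields $L$ of degree at most $d$ and all $x\in L\setminus\{0,1\}$ satisfy}
\begin{equation}\label{eq:abc}
h(x)\le\kappa\,(\rad_L(x)+d_L)+c.
\end{equation}

We say that \emph{weak} $(abc)_d$ holds if \eqref{eq:abc} is true for one pair $(\kappa,c)$, however large.

OpenAI has announced a proof of the $abc$ conjecture over number fields. It is used in \cite{hnf}, and \cite{er} cites a Lean formalization. We have not seen this proof, and we do not know whether it gives the uniformity in $L$ stated above. Our arguments need that uniformity, since they involve infinitely many fields. We therefore keep \eqref{eq:abc} as an explicit assumption.

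\subsubsection{Main result for the Hasse principle}

\noindent\textbf{Theorem A.}
\emph{Let $k$ be a number field and let $n\ge2$. Assume weak $(abc)_d$ for $d=n[k:\QQ]$. Then there is a smooth complete intersection $X$ of dimension $n$ over $k$ with $X(k)=\emptyset$ and $X(k_v)\neq\emptyset$ for all places $v$.}

\paragraph{Obstructions.} If $n\ge3$, then $X$ is geometrically simply connected and $\mathrm{Br}(X)=\mathrm{Br}(k)$ by \cite[App.~A]{pv}. Hence the \'etale Brauer--Manin set of $X$ contains all adelic points.

\paragraph{Known results.} Sarnak--Wang \cite{sw} deduced from a conjecture of Lang that the Hasse principle fails for certain smooth hypersurfaces in $\PP^4$. Poonen \cite{po1} obtained complete intersections from the Bombieri--Lang conjecture, by passing from a variety with few rational points to one with none. The last step of our proof follows this idea. Poonen's unconditional counterexamples \cite{po3} to the sufficiency of the \'etale Brauer--Manin obstruction are not simply connected. Smeets \cite{sm} obtained simply connected ones from the $abc$ conjecture. These last two constructions use a fibration over a curve, and a smooth complete intersection of dimension at least three has no such fibration.

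\paragraph{Hypersurfaces.} Our examples have codimension larger than their dimension. We prove nothing about hypersurfaces.

\subsection{Prescribing the rational points}

The next result shows that the set of rational points of a smooth complete intersection can be that of any projective variety.

\medskip\noindent\textbf{Theorem B.}
\emph{Let $V\subseteq\PP^t_k$ be a closed subvariety, where $t\ge1$, and let $g\ge2t$. Assume $(abc)_d$ for $d=(2g+2)[k:\QQ]$. Then there are a linear embedding $\PP^t\hookrightarrow\PP^{8g+8}$ and a smooth complete intersection $X\subset\PP^{8g+8}_k$ of dimension $g$ such that}
\[
V\subset X,\qquad X(k)=V(k),\qquad X(k_v)\ne\emptyset\ \text{ \emph{for all} } v.
\]

Here $V$ may be singular or reducible.

\paragraph{Applications.} After the negative solution of Hilbert's tenth problem over $\QQ$ by OpenAI \cite{oai}, it was shown that $\ZZ$ is diophantine in $\QQ$; see \cite[Thm A]{bb}. By \cite[Thm A]{hnf}, the same holds in every totally real number field, and in every number field if one uses the $abc$ conjecture. Theorem B carries these results over to smooth complete intersections.

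\medskip\noindent\textbf{Corollary C.}
\emph{Assume $(abc)_d$ for all $d$.
\begin{itemize}
\item[(i)] Let $k$ be a number field in which $\ZZ$ is diophantine. There is $g\ge3$ such that no algorithm decides whether a smooth complete intersection of $7g+8$ quadrics in $\PP^{8g+8}_k$ has a $k$-point, even if it is known to have points over all completions.
\item[(ii)] There is a smooth complete intersection $X$ over $\QQ$ such that the closure of $X(\QQ)$ in $X(\RR)$ has infinitely many connected components.
\end{itemize}}

Part (ii) says that Mazur's conjecture \cite{ma} fails for a smooth complete intersection.

\subsection{Power values of polynomials}

Let $s\in k[T]$ be monic and separable of degree $N$, and let $m$ be a prime. We say that a nonzero $F\in k[T]$ is \emph{$m$-admissible} if its image in $k[T]/(s)$ is an $m$-th power. Any nonzero $F$ can be written uniquely as
\[
F=aF_0G^m,
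\]
with $a\in k^\times$ and $F_0,G\in k[T]$ monic, such that all roots of $F_0$ have multiplicity less than $m$. We call $F_0$ the \emph{$m$-free part} of $F$.

\medskip\noindent\textbf{Theorem D.}
\emph{Let $n\ge1$ and $m_0\ge2$ satisfy $N(1-1/m_0)>2n$, and assume $(abc)_d$ for $d=n[k:\QQ]$. Then there is a finite set which contains the $m$-free part of every $m$-admissible polynomial of degree at most $n$, for all primes $m\ge m_0$.}

\medskip
For large $m_0$ the condition is $N\ge2n+1$, which is optimal by \S\ref{sec:B}. Theorem D is a version for exact powers of a theorem of Pasten \cite{pa} on powerful values, and the idea of applying Vojta's inequality to the roots of $F$ is his. The case $n=m=2$ is B\"uchi's problem, whose geometry was studied by Vojta \cite{vo2}. With the exponent $1+\epsilon$, the bare existence of a counterexample to the Hasse principle can also be obtained by combining the methods of \cite{pa} and \cite{po1}, although we have not seen this recorded. Our contributions are the optimal threshold, the reduction to weak $(abc)_d$, the explicit family and Theorem B.

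\subsubsection{Ideas of the proofs}

The $m$-th roots of admissible polynomials of degree at most $n$ form a smooth complete intersection $B$ of dimension $n$. A rational point of $B$ gives at most $n$ algebraic points of $\PP^1$, the roots of $F$. They take the place of the missing fibration.

At a prime where a root $\theta$ of $F_0$ meets a root of $s$, either the order of contact is at least $m$, or $\theta$ meets another root of $F$. Ramification in $k(\theta)$ also forces roots to meet. The main local point is that the mutual contact of the roots accounts for both effects at once. This gives Proposition~\ref{prop:key}, and then \eqref{eq:abc} bounds the height of $\theta$.

For $m>n$ we find that $B(k)$ is finite, and a twisted cyclic cover of $B$ proves Theorem A. For $m=2$ and $n=2r$, the squares give a linear subspace $\PP^r\subset B$, and the closure of $B(k)$ has dimension only $r$. We put $V$ into this subspace and cut $B$ with $r+1$ general hypersurfaces through $V$.

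\section{Conventions and notation}

Throughout, $k$ is a number field. A smooth complete intersection of dimension $g$ in $\PP^r$ is a subscheme defined by $r-g$ forms whose Jacobian matrix has rank $r-g$ at each of its geometric points. It is geometrically integral if $g\ge1$.

\paragraph{Heights.} Let $M/k$ be finite and let $\mathfrak p$ be a finite place of $M$ above the place $v$ of $k$. We normalize the valuation $v_{\mathfrak p}$ by $v_{\mathfrak p}(k^\times)=\ZZ$, and we put
\[
\omega_{\mathfrak p}=\frac{[M_{\mathfrak p}:k_v]}{[M:\QQ]}\log N_v.
\]
For distinct $x,y\in M$ let
\[
\delta_{\mathfrak p}(x,y)=v_{\mathfrak p}(x-y)-\min(0,v_{\mathfrak p}(x))-\min(0,v_{\mathfrak p}(y)).
\]
This number is nonnegative, and it is positive exactly when $x$ and $y$ have the same reduction in $\PP^1$. It does not change if $x$ and $y$ are both inverted. The product formula gives
\begin{equation}\label{eq:liouville}
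\sum_{\mathfrak p}\omega_{\mathfrak p}\max(0,v_{\mathfrak p}(x))\le h(x)\quad(x\ne0),\qquad
\sum_{\mathfrak p}\omega_{\mathfrak p}\delta_{\mathfrak p}(x,y)\le h(x)+h(y)+\log2.
\end{equation}

\paragraph{Conductors.} Let $\Sigma\subset\PP^1(\bar k)$ be finite and Galois stable, let $\theta\in\bar k\setminus\Sigma$ and put $L=k(\theta)$. We define
\[
r_\Sigma(\theta)=\frac1{[L:\QQ]}\sum_w\log N_w.
\]
Here $w$ runs over the finite places of $L$ such that, at some place of $\bar k$ above $w$, the point $\theta$ has the same reduction as a point of $\Sigma$. Evaluating a binary form with zero set $\Sigma$ gives the standard bound
\begin{equation}\label{eq:trivial}
r_\Sigma(\theta)\le|\Sigma|\,h(\theta)+O(1).
\end{equation}

\section{The varieties $B$}\label{sec:B}

Let $s\in k[T]$ be monic and separable of degree $N$, with set of roots $\Sigma$. Let $1\le n<N$ and let $m$ be a prime. Put $A=k[T]/(s)$, and identify the polynomials of degree at most $n$ with a subspace $A_n\subseteq A$. In the projective space $\PP(A)\cong\PP^{N-1}$ of lines in $A$ we define
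\[
B=B(s,n,m):\qquad z^m\in A_n.
\]
This condition consists of $N-n-1$ equations of degree $m$.

\begin{lemma}\label{lem:smooth}
The scheme $B$ is a smooth complete intersection of dimension $n$, and $z\mapsto z^m$ is a finite morphism $\pi:B\to\PP(A_n)$.
\end{lemma}

\begin{proof}
Over $\bar k$, the algebra $A$ is the algebra of functions on $\Sigma$. Thus $\pi$ is the restriction of the coordinatewise $m$-th power map, which is finite.

Let $z\ne0$ with $z^m\in A_n$. The zero set $\Sigma_0\subset\Sigma$ of $z$ has at most $n$ elements. The image of the differential of the $m$-th power map at $z$ consists of the functions vanishing on $\Sigma_0$. By interpolation, these functions together with $A_n$ span $A$. Hence the differential of $A\to A/A_n$, $z\mapsto z^m$, is surjective at $z$.
\end{proof}

The same proof works over any field of characteristic different from $m$.

\paragraph{Lines.} Suppose that $N\le2n$, and write $s=s_1s_2$ over $\bar k$ with $1\le\deg s_i\le n$. For $(\lambda:\mu)\in\PP^1$, put $z(b)=\mu s_2(b)^{1/m}$ at the roots $b$ of $s_1$, and $z(b)=\lambda s_1(b)^{1/m}$ at the roots of $s_2$. Then $z^m=\lambda^ms_1+\mu^ms_2$, so $B$ contains a line defined over a number field. Taking $m>n$, we see that the conclusion of Theorem D fails over that field.

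\section{Conductors and discriminants of roots}

In this section we prove the unconditional estimate on which the other results rest. We keep the notation of Section~\ref{sec:B}.

\begin{proposition}\label{prop:key}
Let $F$ be $m$-admissible of degree at most $n$. Let $\theta$ have maximal height among the roots of the $m$-free part of $F$, and suppose that $\theta\notin\Sigma$. Then
\[
r_\Sigma(\theta)+d_{k(\theta)}\le\Big(\frac Nm+2n-2\Big)h(\theta)+O(1),
\]
where the implied constant depends only on $k$, $s$ and $n$.
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:key}}

Write $F=aF_0G^m$ and $L=k(\theta)$. Let $R$ consist of the roots of $F_0$ and of those $b\in\Sigma$ with $F(b)=0$. This is a Galois stable set of roots of $F$, so $|R|\le n$. Put $M=k(R\cup\Sigma)$.

\paragraph{1.} We first express the left hand side as a sum of local terms. Let $S$ be the set of finite places of $k$ which lie above a prime $p\le n$, or at which $s$ is not integral, or at which its discriminant is not a unit. As $[L:k]\le n$, the places above $S$ contribute $O(1)$ to $r_\Sigma(\theta)$ and to $d_L$, and $L/k$ is tamely ramified at all other finite places.

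Let $\mathfrak p$ be a finite place of $M$ not above $S$, with inertia group $I\subseteq\mathrm{Gal}(M/k)$. The points of $\Sigma$ are integral at $\mathfrak p$ and have distinct reductions. Hence they are fixed by $I$. The cardinality $e=e_{\mathfrak p}$ of the orbit $I\theta$ is the ramification index over $k$ of the place $w$ of $L$ below $\mathfrak p$. Define
\[
\lambda_{\mathfrak p}=\max(0,v_{\mathfrak p}(s(\theta))),\qquad
\gamma_{\mathfrak p}=\sum_{\rho\in R\setminus\{\theta\}}\delta_{\mathfrak p}(\theta,\rho),\qquad
c_{\mathfrak p}=\begin{cases}1&\text{if }\lambda_{\mathfrak p}>0,\\ 1-1/e&\text{if }\lambda_{\mathfrak p}=0.\end{cases}
\]
The place $w$ occurs in $r_\Sigma(\theta)$ exactly when $\lambda_{\mathfrak p}>0$, and its exponent in the different of $L/k$ is $e-1$. Since $\sum_{\mathfrak p\mid w}\omega_{\mathfrak p}=e\log N_w/[L:\QQ]$, we obtain
\begin{equation}\label{eq:localsum}
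r_\Sigma(\theta)+d_L=\sum_{\mathfrak p\nmid S}\omega_{\mathfrak p}c_{\mathfrak p}+O(1).
\end{equation}
In steps 2--4 we prove that
\begin{equation}\label{eq:local}
c_{\mathfrak p}\le\gamma_{\mathfrak p}+\lambda_{\mathfrak p}/m.
\end{equation}
We shall use the following fact. If $\rho\in M$, $y\in M^I$ and $v_{\mathfrak p}(\rho-y)>0$, then
\begin{equation}\label{eq:gap}
v_{\mathfrak p}(\rho-y)\ge1/|I\rho|.
\end{equation}
Indeed, the value group of $M^I(\rho)$ is $|I\rho|^{-1}\ZZ$.

\paragraph{2.} We claim that $\delta_{\mathfrak p}(\theta,\rho)\ge1/e$ for each $\rho\in I\theta\setminus\{\theta\}$. Replacing $\theta$ and $\rho$ by their inverses if necessary, we may assume for this claim that $\theta$ is integral at $\mathfrak p$. The fields $M^I$ and $M$ have the same residue field, so there is $y\in M^I$ with $v_{\mathfrak p}(\theta-y)>0$. By \eqref{eq:gap}, both $\theta-y$ and its conjugate $\rho-y$ have valuation at least $1/e$. This proves the claim.

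Thus the orbit $I\theta$ contributes at least $1-1/e$ to $\gamma_{\mathfrak p}$, and \eqref{eq:local} holds when $\lambda_{\mathfrak p}=0$.

\paragraph{3.} Suppose from now on that $\lambda_{\mathfrak p}>0$. There is a unique $b\in\Sigma$ with the same reduction as $\theta$, and $\lambda_{\mathfrak p}=v_{\mathfrak p}(\theta-b)$. Let $C\subseteq R$ be the set of points with this reduction. It is $I$-stable and contains $I\theta$.

Assume that $C$ contains a second orbit, of cardinality $e'$. By \eqref{eq:gap} with $y=b$, each $\rho$ in this orbit satisfies $\delta_{\mathfrak p}(\theta,\rho)\ge\min(1/e,1/e')$. The orbit therefore contributes at least $1/e$ to $\gamma_{\mathfrak p}$. Together with step 2 this gives $\gamma_{\mathfrak p}\ge1$, and \eqref{eq:local} follows.

\paragraph{4.} Assume that $C=I\theta$. Then $b\notin R$, because $b$ is fixed by $I$ and $b\ne\theta$. Since $N>|R|$, there is also $b'\in\Sigma$ whose reduction differs from those of all points of $R$. By the definition of $R$, the values $F(b)$ and $F(b')$ are nonzero. They are $m$-th powers in $k(\Sigma)$, and hence so is
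\[
\frac{F_0(b)}{F_0(b')}=\prod_\rho\Big(\frac{b-\rho}{b'-\rho}\Big)^{\mu_\rho}.
\]
Here $\rho$ runs over the roots of $F_0$ and $\mu_\rho$ is its multiplicity in $F_0$. As $k(\Sigma)\subseteq M^I$, the valuation of this product lies in $m\ZZ$.

The factors with $\rho\notin C$ are units at $\mathfrak p$. Indeed, if $\rho$ is integral then numerator and denominator are both units, and otherwise they both have valuation $v_{\mathfrak p}(\rho)$. So the product has valuation $\mu_\theta e\lambda_{\mathfrak p}$. Now $e\lambda_{\mathfrak p}$ is a positive integer and the prime $m$ does not divide $\mu_\theta$. It follows that
\[
e\lambda_{\mathfrak p}\ge m.
\]
If $e=1$, then $\lambda_{\mathfrak p}/m\ge1$. If $e\ge2$, then all $\rho\in I\theta$ satisfy $v_{\mathfrak p}(\rho-b)=\lambda_{\mathfrak p}$, and therefore
\[
\gamma_{\mathfrak p}\ge(e-1)\lambda_{\mathfrak p}\ge m(e-1)/e\ge1.
\]
This proves \eqref{eq:local} in all cases.

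\paragraph{5.} Finally we sum over $\mathfrak p$. By \eqref{eq:liouville},
\[
\sum\omega_{\mathfrak p}\lambda_{\mathfrak p}\le h(s(\theta))\le Nh(\theta)+O(1).
\]
Each $\rho\in R$ is a root of $F_0$ or lies in $\Sigma$, so $h(\rho)\le h(\theta)+O(1)$. Thus \eqref{eq:liouville} also gives
\[
\sum\omega_{\mathfrak p}\gamma_{\mathfrak p}\le(2n-2)h(\theta)+O(1).
\]
The proposition now follows from \eqref{eq:localsum} and \eqref{eq:local}. \qed

\section{Rational points on $B$}

In this section we combine Proposition~\ref{prop:key} with \eqref{eq:abc}, using Belyi maps as in Elkies \cite{el}.

Let $\beta\in\QQ(T)$ have degree $D\ge1$ and be unramified outside $\Sigma'=\beta^{-1}\{0,1,\infty\}$. The Riemann--Hurwitz formula gives $|\Sigma'|=D+2$. Let $\theta\in\bar k\setminus\Sigma'$ have degree at most $n$ over $k$, and put $L=k(\theta)$. Then $h(\beta(\theta))=Dh(\theta)+O(1)$. As $\beta$ has good reduction at all but finitely many primes, we also have $\rad_L(\beta(\theta))\le r_{\Sigma'}(\theta)+O(1)$. So if \eqref{eq:abc} holds with exponent $\kappa$ in degree $n[k:\QQ]$, then
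\begin{equation}\label{eq:belyi}
Dh(\theta)\le\kappa\,(r_{\Sigma'}(\theta)+d_L)+O(1).
\end{equation}

\subsection{Proof of Theorem D}

By Belyi's theorem we can choose $\beta$ with $\Sigma\subseteq\Sigma'$. Let $m\ge m_0$ be a prime, and let $F$ be $m$-admissible of degree at most $n$ with $F_0\ne1$. Let $\theta$ be a root of $F_0$ of maximal height. By Northcott's theorem, it suffices to bound $h(\theta)$ independently of $F$ and $m$. We may assume that $\theta\notin\Sigma'$.

Applying \eqref{eq:trivial} to $\Sigma'\setminus\Sigma$ and Proposition~\ref{prop:key} to $\Sigma$, we get
\[
r_{\Sigma'}(\theta)+d_L\le(D-\eta)h(\theta)+O(1),\qquad\eta=N(1-1/m_0)-2n>0.
\]
Choose $\kappa>1$ with $\kappa(D-\eta)<D$. Then \eqref{eq:belyi} bounds $h(\theta)$. \qed

\subsection{The case of an arbitrary exponent}

If $\kappa$ is large, the loss from $\Sigma'\setminus\Sigma$ is too great. We avoid it by choosing $\Sigma=\Sigma'$.

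\begin{proposition}\label{prop:weak}
Let $n\ge1$ and assume weak $(abc)_d$ for $d=n[k:\QQ]$. Then there are $s$ and $m$ such that $B(s,n,m)$ has only finitely many $k$-points.
\end{proposition}

\begin{proof}
Let $\kappa\ge1$ be an exponent for which \eqref{eq:abc} holds. Take an integer $D>2n\kappa$ and put $\beta=(2T/(T-1))^D$. This map is ramified only at $0$ and $1$, and $\infty\notin\Sigma'$. Let $s\in\QQ[T]$ be the monic separable polynomial with zero set $\Sigma'$. Then $N=D+2$. Choose a prime $m\ge N$.

Since $m>n$, every nonzero polynomial of degree at most $n$ is a constant multiple of its $m$-free part. Let $F$ be such a polynomial which is $m$-admissible and nonconstant, and let $\theta$ be a root of maximal height. If $\theta\notin\Sigma'$, then Proposition~\ref{prop:key} and \eqref{eq:belyi} give
\[
Dh(\theta)\le\kappa(2n-1)h(\theta)+O(1).
\]
Hence $h(\theta)$ is bounded, and $\pi(B(k))$ is finite. As $\pi$ is a finite morphism, $B(k)$ is finite.
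\end{proof}

The splitting field of $s$ depends on $\kappa$. This causes no circularity, because \eqref{eq:abc} is applied only in the fields $k(\theta)$.

\section{Counterexamples to the Hasse principle}

\subsection{Proof of Theorem A}

Let $B\subset\PP^{N-1}$ be as in Proposition~\ref{prop:weak}, and fix a representative $z_P\in A$ of each $P\in B(k)$. Note that $1\in A$ defines a $k$-point of $B$. By Bertini's theorem there is a form $f$ of degree $m$ over $k$ which vanishes at no point of $B(k)$ and cuts out a smooth divisor $B_f\subset B$. We scale $f$ so that $f(1)=1$.

The divisor $B_f$ is geometrically integral, since it is a smooth complete intersection of dimension $n-1\ge1$. By the Lang--Weil estimate and Hensel's lemma, $B_f(k_v)\ne\emptyset$ for all $v$ outside a finite set $S_1$. Choose a finite place $v_0\notin S_1$ at which all $f(z_P)$ are units. Weak approximation gives $u\in k^\times$ which has valuation one at $v_0$ and is an $m$-th power in $k_v$ for all $v\in S_1$. Define
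\[
X\subset\PP^N:\qquad z^m\in A_n,\quad y^m=uf(z).
\]
No point of $X$ has $z=0$. The Jacobian criterion shows that $X$ is a smooth complete intersection of dimension $n$: we use the smoothness of $B$ where $y\ne0$, and that of $B_f$ where $y=0$.

If $v\notin S_1$, then $X(k_v)\supseteq B_f(k_v)$ is nonempty. If $v\in S_1$, then $(z,y)=(1,u^{1/m})$ lies in $X(k_v)$. A $k$-point of $X$ would give $y^m=uf(z_P)$ for some $P\in B(k)$ and $y\in k$. This is impossible, since the right hand side has valuation one at $v_0$. \qed

\subsection{Proof of the Corollary}

Let $m\ge11$ and let $X$ be defined by \eqref{eq:system}. The equations say that $x_i=F(i)$ for a polynomial $F$ of degree at most three. Over $\bar\QQ$ the variety $X$ is therefore isomorphic to $B$ with $\Sigma=\{0,\dots,7\}$ and $n=3$. It is a smooth threefold by Lemma~\ref{lem:smooth}.

\paragraph{1.} We first find local points. The number $u$ is an $m$-th power in $\RR$. It is also an $m$-th power in $\QQ_p$ for all $p\le16m^{10}$, because $u\equiv1$ modulo $p$ and modulo $m^2$. Over these fields $X$ has the point $(1:\dots:1:u^{-1/m})$.

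For $p>16m^{10}$ we put $z_6=z_7=0$. The system then says that the six numbers
\[
z_i^m/((i-6)(i-7)),\qquad0\le i\le5,
\]
are in arithmetic progression. By Lemma~\ref{lem:smooth} over $\bar{\mathbb F}_p$, these four equations define a smooth complete intersection curve in $\PP^5$ over $\mathbb F_p$. Its genus $g$ satisfies $2g-2=m^4(4m-6)$, so $2g<4m^5<\sqrt p$. Weil's bound gives an $\mathbb F_p$-point, and Hensel's lemma lifts it to a point of $X(\QQ_p)$.

\paragraph{2.} Now let $(z_i)\in X(\QQ)$, with associated polynomial $F\ne0$. We apply Theorem D with $k=\QQ$, $\Sigma=\{0,\dots,6\}$, $n=3$ and $m_0=11$. This is possible because $7\cdot\frac{10}{11}>6$. Up to a scalar, $F$ therefore lies in a finite set which depends neither on $m$ nor on $u$.

A rational number other than $0,\pm1$ is an $m$-th power for only finitely many $m$. So if $m$ is large, then all nonzero values among $F(0),\dots,F(6)$ agree up to sign. After scaling we have $z_0,\dots,z_6\in\{0,\pm1\}$. The last equation of \eqref{eq:system} then shows that $F(7)$ is an integer with $|F(7)|\le15$.

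\paragraph{3.} We claim that $F(7)\ne0$. Otherwise $F$ has degree $e\in\{1,2,3\}$ and takes values in $\{0,\pm1\}$ at $0,\dots,7$. Its $e$-th difference is a nonzero integer $\Delta$. According as $e=1,2,3$, we get
\begin{align*}
7|\Delta|&=|F(7)-F(0)|\le1,\\
9|\Delta|&=|F(7)-2F(4)+F(1)|\le3,\\
8|\Delta|&=|F(7)-3F(5)+3F(3)-F(1)|\le7.
\end{align*}
Each of these is absurd, which proves the claim.

As $u>15$ is prime, $F(7)$ is a unit at $u$. This contradicts $F(7)=uz_7^m$. \qed

\section{Complete intersections with prescribed rational points}

In this section we prove Theorem B and Corollary C. We start with two unconditional lemmas.

\begin{lemma}\label{lem:cut}
Let $B\subset\PP^{N-1}_k$ be a smooth complete intersection of dimension $n$ containing a linear subspace $\Lambda\cong\PP^t_k$. Suppose that the Zariski closure $Y$ of $B(k)$ has dimension at most $r$, and that $n\ge r+2t+1$. Let $V\subseteq\Lambda$ be the common zero set of some forms of degree $\delta$ over $k$. Then there are $r+1$ forms of degree $\delta$ over $k$, vanishing on $V$, which cut out of $B$ a smooth complete intersection $X$ of dimension $n-r-1$ with $X(k)=V(k)$.
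\end{lemma}

\begin{proof}
Let $W$ be the space of forms of degree $\delta$ on $\PP^{N-1}$ which vanish on $V$. It contains all products $\ell q$, where $\ell$ is a linear form vanishing on $\Lambda$ and $q$ has degree $\delta-1$. It also contains extensions of the equations of $V$. Thus its base locus is $V$.

Consider a general tuple $(Q_0,\dots,Q_r)\in W^{r+1}$. It has no common zero on $Y\setminus V$, since each point outside $V$ imposes $r+1$ independent linear conditions and $\dim Y\le r$. By Bertini's theorem, its zero scheme in $B\setminus V$ is smooth of codimension $r+1$.

Let $x\in V(\bar k)$, and let $E_x\subseteq T_x^*B$ be the space of differentials at $x$ of the elements of $W\otimes\bar k$. The products $\ell q$ show that $E_x$ contains the annihilator of $T_x\Lambda$. Hence $\dim E_x\ge n-t$. The tuples whose differentials are linearly dependent in $T_x^*B$ therefore have codimension
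\[
\dim E_x-r\ge n-t-r>t\ge\dim V.
\]
So a general tuple has independent differentials at every point of $V$.

As $k$ is infinite, some tuple over $k$ has all three properties. The resulting $X$ is smooth, and $V(k)\subseteq X(k)\subseteq(X\cap Y)(k)\subseteq V(k)$.
\end{proof}

The second lemma is classical.

\begin{lemma}\label{lem:Z}
There is a finite subscheme $Z\subset\PP^1_k$ with $Z(k)=\emptyset$ and $Z(k_v)\ne\emptyset$ for all $v$.
\end{lemma}

\begin{proof}
Take primes $p\equiv1\bmod8$ and $q\equiv1\bmod8p$ which are unramified in $k$. The polynomial $(T^2-p)(T^2-q)(T^2-pq)$ has no root in $k$. By quadratic reciprocity it has a root in every completion of $\QQ$.
\end{proof}

\subsection{Proof of Theorem B}\label{sec:proofB}

Put $r=g+1$, $n=2r$, $N=8r+1$ and $s=\prod_{i=1}^N(T-i)$. Then $B=B(s,n,2)$ is a smooth complete intersection of $6g+6$ quadrics in $\PP^{8g+8}$.

As $N/2>2n$, Theorem D shows that $\pi(B(k))$ consists of points $[F_0G^2]$, with $F_0$ in a finite set and $\deg G\le r$. These points lie in a closed subset of dimension at most $r$. Since $\pi$ is finite, the closure of $B(k)$ has dimension at most $r$ as well.

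The square of a polynomial of degree at most $t$ lies in $A_n$. Hence $B$ contains the linear subspace $\Lambda=\PP(A_t)$, which we identify with $\PP^t$. We place the scheme $Z$ of Lemma~\ref{lem:Z} on a line in $\Lambda$, and we choose $\delta$ such that $V\cup Z$ is the common zero set of forms of degree $\delta$.

The assumption $g\ge2t$ means that $n\ge r+2t+1$. So Lemma~\ref{lem:cut} gives $g+2$ forms of degree $\delta$ which cut out of $B$ a smooth complete intersection $X$ of dimension $g$, with $V\cup Z\subset X$ and $X(k)=V(k)$. It has points over all completions because it contains $Z$. \qed

\subsection{Proof of Corollary C}

We use the following theorem of Poonen \cite[Thm 1.3]{po2}. If $U$ is an open subvariety of a projective $k$-variety $\bar U$, then there are a projective $k$-variety $Y$ and a morphism $Y\to\bar U$ which maps $Y(k)$ onto $U(k)$.

Let $H\subseteq\ZZ$ be recursively enumerable. Since $\ZZ$ is diophantine in $k$, the Davis--Putnam--Robinson--Matiyasevich theorem gives an affine $k$-variety $U$ and a regular function mapping $U(k)$ onto $H$. Choose $\bar U$ so that this function extends to a morphism to $\PP^1$. Poonen's theorem then yields a projective variety $Y\subseteq\PP^t$ and a morphism
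\[
\tau:Y\to\PP^1\qquad\text{with}\qquad\tau(Y(k))=H.
\]

To prove (i), take $H$ to be non-recursive. Place $Z$ on a line in $\PP^t$, and for $a\in\ZZ$ put $V_a=\tau^{-1}(a)\cup Z$. The sets $V_a$ are defined by forms of a fixed degree, which can be computed from $a$. After a Veronese embedding we may assume that this degree is two. Fix $g\ge\max(3,2t)$, and fix $\PP^t=\Lambda\subset B$ as in \S\ref{sec:proofB}.

Given $a$, we can list all tuples of $g+2$ quadrics over $k$ which vanish on $V_a$ and cut out of $B$ a smooth complete intersection $X$ of dimension $g$. Indeed, both conditions are decidable by elimination theory. Each such $X$ is defined by $7g+8$ quadrics and has points over all completions.

If $a\in H$, then every $X$ in the list has a $k$-point. If $a\notin H$, then by Lemma~\ref{lem:cut} some $X$ in the list has none. An algorithm as in (i) would thus make $\ZZ\setminus H$ recursively enumerable. This contradicts the choice of $H$.

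To prove (ii), take $k=\QQ$ and $H=\ZZ$, and apply Theorem B with $V=Y$. The closure of $X(\QQ)=Y(\QQ)$ lies in $Y(\RR)$, and $\tau$ maps it continuously onto $\ZZ\cup\{\infty\}\subset\PP^1(\RR)$. Hence it has infinitely many connected components. \qed

\end{document}
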